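\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Constrained minimisers of the periodic KdV integrals]{The space of constrained minimisers\\ of the periodic KdV integrals\\ and the concavity of the KdV Hamiltonian}
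\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the minimum problem of Kruskal, Zabusky and Lax for the conserved integrals of the KdV equation on the circle. For all attainable values of the first $N$ integrals, the minimisers of the next one form a single isospectral torus, and there are no other local minimisers. The tori which occur are singled out by an evenness condition on the labels of their open gaps. We also prove the conjecture of Korotyaev and Kuksin that the nonlinear part of the KdV Hamiltonian is strictly concave at every point of the cone $\ell^2_+$ of actions. Both proofs rest on Whitham flows.
\end{abstract}

\maketitle

\section{Introduction and Definitions}

\subsection{Introduction}
One of the first constructions of finite gap solutions of the Korteweg--de Vries (KdV) equation $u_t=-u_{xxx}+6uu_x$ on the circle was variational. Following a suggestion of Kruskal and Zabusky, Lax \cite{Lax} minimised the conserved integral $F_N$ among periodic functions with prescribed values of the preceding integrals. He showed that the minimum is attained and that the minimisers have at most $N$ open gaps, see also \cite{Nov}. This leaves three questions. Which finite gap potentials are minimisers? Do the constraints determine the minimising torus? Which constraints can be met?

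On the real line the corresponding problem is now understood. Maddocks and Sachs \cite{MS} showed that multisolitons are local minimisers. Their global minimality was proved for two solitons by Albert and Nguyen \cite{AN} and in general by Laurens \cite{Lau}. On the circle the case $N=1$ belongs to the classical theory of cnoidal waves, see \cite{ABS}. For higher genus, Nivala and Deconinck \cite{ND} combined the integrals into Lyapunov functions near a given finite gap torus. We know of no global answer for $N\ge2$. Here we answer the three questions for every $N$.

The second problem concerns the Hamiltonian $F_1$ as a function of the actions $I_n$. Krichever, and Bikbaev and Kuksin \cite{BK}, proved that its Hessian is non--degenerate on each finite gap family. Korotyaev and Kuksin \cite{KK} showed that its nonlinear part extends to a continuous concave function on $\ell^2_+$, and conjectured that it is strictly concave with respect to the $\ell^2$--norm. Kappeler, Maspero, Molnar and Topalov \cite{KMMT} proved that the extension is analytic and confirmed the conjecture near $I=0$. Kappeler and Molnar \cite{KM} obtained non--degeneracy on an open dense set. We prove the conjecture everywhere, with a constant which depends only on $\sup_nI_n$.

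Our approach is taken from Carberry, Kilian, Klein and Schmidt \cite{CKKS}, who parameterise the genus two spectral curves of constant mean curvature tori by a triangle. They choose Whitham vector fields whose images under the map of interest are coordinate vector fields, and follow them until the spectral curve degenerates. We do this for the maps $(F_0,\dots,F_s)$. In our setting the genus is not fixed, so one flow does not suffice. We concatenate finitely many, and each of them ends on a face of a box in the coordinates of Marchenko and Ostrovskii \cite{MO}.

\subsection{The integrals $F_m$}
Let $\calH^N$ be the Sobolev space of real functions on $\bbR/\bbZ$ with mean zero and $N$ derivatives in $L^2$. For smooth $u$ put
\begin{align*}
r_1&=u,&r_{j+1}&=-r_j'-\sum_{i=1}^{j-1}r_ir_{j-i},&F_m(u)&=\frac{(-1)^{m+1}}{2}\int_0^1r_{2m+3}\,dx\qquad(m\ge0).
\end{align*}
Integration by parts gives the familiar form (see \cite{Lax,KP})
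\begin{equation}\label{eq:Fm}
F_m(u)=\int_0^1\Big(\tfrac12\big(u^{(m)}\big)^2+P_m\big(u,\dots,u^{(m-1)}\big)\Big)dx .
\end{equation}
Here $P_0=0$, $P_1=u^3$, and for $m\ge2$ the polynomial $P_m$ is at most quadratic in $u^{(m-1)}$. This extends $F_m$ to $\calH^m$. Lax also prescribes the mean of $u$. Adding a constant to $u$ changes $F_m$ by an affine function of the lower integrals, so nothing is lost by taking the mean to be zero. We write
\begin{align*}
\phi_N&=(F_0,\dots,F_{N-1}):\calH^N\to\bbR^N,&\calC_N&=\phi_N[\calH^N].
\end{align*}
We call $u\in\calH^N$ a \emph{(local) minimiser of order $N$} if it is a (local) minimum point of $F_N$ on the fibre of $\phi_N$ through $u$.

\subsection{Spectral data}
We recall standard facts on Hill's equation $-y''+uy=\lambda y$ with $u\in\calH^0$, see \cite{MO,KP}. Let $\Delta(\lambda)$ be the trace of its monodromy. The roots of $\Delta^2-4$ are
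$$\lambda_0<\lambda_1^-\le\lambda_1^+<\lambda_2^-\le\lambda_2^+<\dots$$
The interval $G_n=[\lambda_n^-,\lambda_n^+]$ is the $n$-th \emph{gap}, and the intervals between $\lambda_0$ and $G_1$ and between consecutive gaps are the \emph{bands}. The derivative $\Delta'$ has one simple root $\beta_n\in G_n$ for each $n\in\bbN=\{1,2,\dots\}$ and no other roots, and $(-1)^n\Delta''(\beta_n)<0$. We define $t_n\ge0$ and $h_n\ge0$ by
$$t_n=(-1)^n\Delta(\beta_n)-2=2\cosh h_n-2 .$$
The gap $G_n$ is \emph{open} if it is not a point, which is equivalent to $t_n>0$. Let $S(u)\subset\bbN$ be the set of labels of the open gaps. We call $u$ \emph{finite gap} if $S(u)$ is finite. The set of potentials in $\calH^0$ with the same $\Delta$ as $u$ is denoted by $\Iso(u)$.

The quasimomentum $p$ is the holomorphic function on the upper half plane with $2\cos p=\Delta$, $\IM p>0$ and $p(\lambda_0)=0$. It extends continuously to $\bbR$, where we put $\gamma=\IM p$. It is real and increasing on the bands, imaginary on $(-\infty,\lambda_0]$, and equal to $n\pi+i\gamma$ on $G_n$. The maximum of $\gamma$ on $G_n$ is $h_n$. The \emph{actions} are
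$$I_n=\frac2\pi\int_{G_n}\gamma\,d\lambda .$$

\subsection{The Main Results}
A \emph{block} of $S\subset\bbN$ is a maximal subset of consecutive integers.
\begin{definition}\label{def:d}
For finite $S\subset\bbN$ let $d(S)$ be the sum of $|S|$ and the number of blocks of $S$ which have odd length and do not contain $1$. For infinite $S$ let $d(S)=\infty$. Let $\calG_N$ be the set of sequences $t=(t_n)_{n\in\bbN}$ of non--negative numbers with $d(\supp t)\le N$.
\end{definition}
For example, $d(S)\le2$ means that $S$ is contained in some $\{n,n+1\}$, and $d(S)\le3$ means that $S$ is contained in some $\{1,n,n+1\}$. The set $\calG_N$ is a union of orthants of dimension at most $N$.

\begin{theorem}\label{Th:lax}
Let $N\ge1$.
\begin{enumerate}[(i)]
\item For $u\in\calH^N$ the following are equivalent: $u$ is a local minimiser of order $N$; $u$ is a minimiser of order $N$; $d(S(u))\le N$.
\item For every $\alpha\in\calC_N$ the minimisers of order $N$ in $\phi_N^{-1}(\alpha)$ form exactly one isospectral torus $\Iso(u_\alpha)$. The map $\phi_N$ induces a bijection $\calG_N\to\calC_N$, which is a real analytic immersion on each open orthant.
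\item The point $\alpha$ is interior to $\calC_N$ if and only if $d(S(u_\alpha))=N$. In this case $F_N$ takes every value in $[F_N(u_\alpha),\infty)$ on the smooth elements of $\phi_N^{-1}(\alpha)$. Otherwise $\phi_N^{-1}(\alpha)=\Iso(u_\alpha)$.
\end{enumerate}
\end{theorem}
Starting from $\calC_1=[0,\infty)$, part~(iii) describes all the sets $\calC_N$ recursively.

For the second result let $\ell^2_+$ be the cone of non--negative sequences in $\ell^2$, and put
$$V=\sum_{n}(2\pi n)^3I_n-F_1 .$$
This is a function of the actions which extends analytically to $\ell^2_+$, see Theorem~\ref{Th:quoted}~(d). The KdV frequencies are $(2\pi n)^3-\partial V/\partial I_n$.

\begin{theorem}\label{Th:convex}
For every $R>0$ there exists $\varepsilon_R>0$ such that
$$\Hess_IV(\xi,\xi)\ge\varepsilon_R\|\xi\|_{\ell^2}^2\qquad\text{for all }\xi\in\ell^2\text{ and all }I\in\ell^2_+\text{ with }\sup\nolimits_nI_n\le R .$$
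In particular the map $dV:\ell^2_+\to\ell^2$ is injective and has an invertible derivative at every point. So the KdV frequencies determine the actions.
\end{theorem}

\begin{remark}
For small potentials $F_m$ is close to $\sum_n(2\pi n)^{2m+1}I_n$. In this approximation Lax's problem is a moment problem on the integers \cite{KN}, and $d(S)\le N$ is a form of Gale's evenness condition for the faces of a cyclic polytope \cite{Gal}. Theorem~\ref{Th:lax} says that this answer persists at all amplitudes. In Theorem~\ref{Th:convex} the dependence on $R$ cannot be removed: the Gagliardo--Nirenberg inequality gives $F_1\ge-CF_0^{5/3}$, so $V=O(I_1^{5/3})$ for large $I_1$ on the $I_1$--axis.
\end{remark}

\subsection{Outline of proof}
There is a Whitham vector field $X_n$ which changes $t_n$ and no other $t_m$. Up to a triangular matrix, the derivatives $X_nF_m$ form the Vandermonde matrix of the points $\beta_n$. Hence for any $s+1$ gaps a combination of the $X_n$ fixes $F_0,\dots,F_{s-1}$, lowers $F_s$ at unit speed, and alternately shrinks and enlarges these gaps. Only open gaps can be shrunk. So at a local minimiser of order $N$ no such flow with $s=N$ can start, and this is the condition $d(S)\le N$.

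The same flows compare two distant spectra $t$ and $t'$. We choose the gaps according to the signs of $t-t'$, so that the flow moves $t$ towards $t'$ until one more coordinate agrees. An induction then shows that $t-t'$ changes sign at least $N$ times if the first $N$ integrals agree. For two elements of $\calG_N$ this is impossible.

Finally, the $X_n$ diagonalise the Hessian of $V$. We bound its diagonal entries and the matrix $(X_nI_m)$ independently of the genus.

\subsection{Summary of sections}
Section~\ref{Se:prelim} lists the results which we quote. Sections~\ref{Se:local} and~\ref{Se:global} treat the Whitham flows, first locally and then globally. Theorem~\ref{Th:lax} is proved in Section~\ref{Se:proof1}. We compute the Hessian of $V$ in Section~\ref{Se:hessian} and prove Theorem~\ref{Th:convex} in Section~\ref{Se:proof2}.

\section{Preliminary results}\label{Se:prelim}

\begin{theorem}\label{Th:quoted}\hspace{1em}
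\begin{enumerate}[(a)]
\item {\rm(Birkhoff coordinates \cite{KP})} There is a map $u\mapsto(x_n,y_n)_{n\in\bbN}$ with $x_n^2+y_n^2=2I_n$ which, for every $N\ge0$, is a real analytic diffeomorphism from $\calH^N$ onto the Hilbert space of sequences with $\sum n^{2N+1}(x_n^2+y_n^2)<\infty$. Two potentials have the same $\Delta$ if and only if they have the same actions.
\item {\rm(\cite{MO})} Every non--negative sequence $(t_n)$ with finite support belongs to some $u\in\calH^0$, and it determines $\Delta$.
\item {\rm(\cite{Nov,Lax})} If $u$ is smooth and periodic, and a non--trivial linear combination of the $L^2$--gradients of $F_0,\dots,F_N$ at $u$ is a constant function, then $u$ is finite gap.
\item {\rm(\cite{KMMT})} As a function of the actions, $V$ extends real analytically to a neighbourhood of $\ell^2_+$ in $\ell^2$.
\end{enumerate}
\end{theorem}
By (a), a finite gap potential $u$ is smooth and $\Iso(u)$ is a torus of dimension $|S(u)|$. The next lemma is due to Lax \cite{Lax}. We include the short proof.

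\begin{lemma}\label{L:lax}
Let $N\ge1$.
\begin{enumerate}[(i)]
\item A sequence in $\calH^N$ on which $F_0,\dots,F_N$ are bounded above is bounded. The maps $\phi_N$ and $F_N-\frac12\|u^{(N)}\|^2$ are weakly sequentially continuous on $\calH^N$. In particular every non--empty fibre of $\phi_N$ contains a minimiser of order $N$.
\item Every local minimiser of order $N$ is finite gap.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): We have $|\int u^3|\le\|u'\|\,\|u\|^2$ in the $L^2$--norm, and for $m\ge2$ the integral of $P_m$ is bounded on bounded subsets of $\calH^{m-1}$. So \eqref{eq:Fm} bounds the norms in $\calH^0,\dots,\calH^N$ one after the other. Weak continuity follows from the compactness of the embedding $\calH^N\subset C^{N-1}$. A weak limit of a minimising sequence is therefore a minimiser.

(ii): At a local minimiser $u$ the map $(F_0,\dots,F_N)$ is not a submersion. Hence a non--trivial combination of the gradients is constant, in the sense of distributions. Let $M$ be the highest index which occurs. If $M=0$, then $u=0$. Otherwise the equation expresses $u^{(2M)}$ through derivatives of order at most $M-1$ of polynomials in $u,\dots,u^{(M-1)}$. So $u\in\calH^s$ with $s\ge M$ implies $u\in\calH^{s+2}$. Thus $u$ is smooth and Theorem~\ref{Th:quoted}~(c) applies.
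\end{proof}

We call a sequence $n_0>n_1>\dots>n_s$ in $\bbN$ an \emph{$S$--chain} of length $s+1$ if $n_j\in S$ for all even $j$. Initial segments of $S$--chains are $S$--chains.

\begin{lemma}\label{L:chain}
For finite $S$ the maximal length of an $S$--chain is $d(S)$.
\end{lemma}
\begin{proof}
The terms with even index differ by at least $2$, so a block of length $l$ contains at most $\lceil l/2\rceil$ of them. The length of the chain is at most twice the number of these terms, and is one less if $1$ is among them. A block $\{1,\dots,l\}$ with odd $l$ contains $\lceil l/2\rceil$ of them only if $1$ is among them. So the length is at most $d(S)$. For equality, select from each block the largest element and every second element below it, and let each selected $n>1$ be followed by $n-1$.
\end{proof}

\section{The local Whitham flow}\label{Se:local}
Fix a finite set $T\subset\bbN$. Let $\calM_T$ be the set of functions $\Delta$ of potentials $u\in\calH^0$ with $S(u)\subset T$. By Theorem~\ref{Th:quoted}~(a) the actions identify $\calM_T$ with $[0,\infty)^T$. An analytic function of the $(x_n,y_n)_{n\in T}$ which depends only on the actions is analytic in the actions, up to and including the boundary. Indeed, its restriction to $y=0$ is even in each $x_n$. This applies to $\Delta(\lambda)$, to the simple roots $\lambda_0$ and $\beta_n$, to $t_n$, and to the coefficients of
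\begin{align*}
a(\lambda)&=(\lambda-\lambda_0)\prod_{n\in T}(\lambda-\lambda_n^-)(\lambda-\lambda_n^+),&b(\lambda)&=\prod_{n\in T}(\lambda-\beta_n).
\end{align*}
The spectral curve is $\nu^2=a(\lambda)$. It has a double point at each closed gap with label in $T$.

By reflection, $p$ extends to $\Omega=\bbC\setminus\big((-\infty,\lambda_0]\cup\bigcup_{n\in T}G_n\big)$. Let $\nu$ be the branch of $\sqrt a$ on $\Omega$ which is positive for large real $\lambda$, and let $k=\sqrt\lambda$ be the principal branch. A prime denotes $d/d\lambda$ from now on. Then
\begin{align}\label{eq:p}
p'&=\frac{b}{2\nu},&p&=k-2\sum_{m\ge0}\frac{F_m}{(2k)^{2m+3}}\quad\text{for large }|\lambda|,&I_n&=\frac i\pi\oint_{C_n}p\,d\lambda .
\end{align}
Here $C_n$ is a small anti--clockwise loop around $G_n$. The first two formulae are classical \cite{Nov,MO,KP}, and the third restates the definition of $I_n$. In particular the $F_m$ are analytic functions on $\calM_T$. Vector fields on $\calM_T$ act on $p$ and $\Delta$ at fixed $\lambda$.

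The vector fields in the next lemma are the isoperiodic flows of Grinevich and Schmidt \cite{GS}. We need them also at the double points.

\begin{lemma}\label{L:X}
The map $t=(t_n)_{n\in T}$ is a real analytic diffeomorphism from $\calM_T$ onto $[0,\infty)^T$. The vector fields $X_n=|\Delta''(\beta_n)|\,\partial/\partial t_n$ obey
\begin{equation}\label{eq:whitham}
X_np=-\frac{p'}{\lambda-\beta_n}.
\end{equation}
\end{lemma}
\begin{proof}
Let a dot denote the derivative along a tangent vector $\dot I\in\bbR^T$ at any point of $\calM_T$. From $2\cos p=\Delta$ we get $\dot p=p'\dot\Delta/\Delta'$, that is
$$\dot p=\frac{c}{2\nu}\qquad\text{with}\qquad c=\frac{b\,\dot\Delta}{\Delta'} .$$
For $m\notin T$ the value $\Delta(\beta_m)=\pm2$ is constant on $\calM_T$, so $\dot\Delta(\beta_m)=0$. Hence $c$ is entire. By \eqref{eq:p} we have $\dot p=O(k^{-3})$, so $c$ is a real polynomial of degree less than $|T|$. If $c=0$, then the last formula in \eqref{eq:p} gives $\dot I=0$. So $\dot I\mapsto c$ is an isomorphism onto these polynomials.

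Define $X_n$ as the analytic vector field with $c=-b/(\lambda-\beta_n)$. It obeys \eqref{eq:whitham} and $X_n\Delta=-\Delta'/(\lambda-\beta_n)$. Since $\Delta'(\beta_m)=0$,
$$X_nt_m=(-1)^m(X_n\Delta)(\beta_m)=\delta_{mn}|\Delta''(\beta_n)| .$$
Thus $t$ has an invertible derivative everywhere. It preserves the faces, because $t_n=0$ is equivalent to $I_n=0$, and it is bijective by Theorem~\ref{Th:quoted}~(b).
\end{proof}

From now on we identify the points of $\calM_T$ with their coordinates $t$. For large $|\lambda|$, equation~\eqref{eq:whitham} reads
$$2\sum_{m\ge0}\frac{X_nF_m}{(2k)^{2m+3}}=\frac1{2k}\Big(1+O(\lambda^{-2})\Big)\sum_{j\ge0}\frac{\beta_n^j}{\lambda^{j+1}},$$
where the bracket is a power series in $\lambda^{-1}$ which does not depend on $n$. Comparing coefficients gives
\begin{equation}\label{eq:vandermonde}
X_nF_m=2^{2m+1}Q_m(\beta_n).
\end{equation}
Here $Q_m$ is a monic polynomial of degree $m$, which depends on the point of $\calM_T$ but not on $n$.

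\begin{lemma}\label{L:Y}
For a sequence $\mathbf n=(n_0>n_1>\dots>n_s)$ in $T$ let
$$Y_{\mathbf n}=-2^{-2s-1}\sum_{j=0}^s\frac{X_{n_j}}{\prod_{l\ne j}(\beta_{n_j}-\beta_{n_l})} .$$
Then $Y_{\mathbf n}F_m=0$ for $m<s$ and $Y_{\mathbf n}F_s=-1$. Moreover $(-1)^jY_{\mathbf n}t_{n_j}<0$ for $j=0,\dots,s$, and $Y_{\mathbf n}t_n=0$ for all other $n$.
\end{lemma}
\begin{proof}
By \eqref{eq:vandermonde}, $-Y_{\mathbf n}F_m$ is $4^{m-s}$ times the divided difference of $Q_m$ at the $s+1$ points $\beta_{n_j}$. This is $0$ for $m<s$ and $1$ for $m=s$. The product in the $j$-th denominator has $j$ negative factors, which gives the signs.
\end{proof}

\section{The global Whitham flow}\label{Se:global}
We count the sign changes of a sequence after omitting its zeros. The \emph{last sign} of a non--zero finite sequence is the sign of the non--zero entry with the largest index. The induction in the next proof resembles that of Gale and Nikaid\^o \cite{GN}, although their hypothesis on principal minors is not used.

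\begin{proposition}\label{P:compare}
Let $t\ne t'$ be points of $\calM_T$ such that $t-t'$ has exactly $s$ sign changes and positive last sign. If $F_m(t)=F_m(t')$ for all $m<s$, then $F_s(t)>F_s(t')$.
\end{proposition}
\begin{proof}
We use induction on the number of non--zero entries of $t-t'$, for all $s$ at once. These entries fall into $s+1$ runs of constant sign. Choosing one label from each run gives $\mathbf n=(n_0>\dots>n_s)$ with
$$(-1)^j\big(t_{n_j}-t'_{n_j}\big)>0\qquad\text{for }j=0,\dots,s .$$
Consider the integral curve of $Y_{\mathbf n}$ which starts at $t$. By Lemma~\ref{L:Y} each coordinate $t_{n_j}$ moves monotonically towards $t'_{n_j}$, and the other coordinates are constant. Until one of the moving coordinates reaches its target, the curve stays in the compact box in $[0,\infty)^T$ with opposite corners $t$ and $t'$. On this box the speeds $|Y_{\mathbf n}t_{n_j}|$ have a positive lower bound. So there is a first time $\tau\in(0,\infty)$ at which a target is reached. Let $t''$ be the corresponding point. Then
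\begin{align*}
F_m(t'')&=F_m(t')\quad\text{for }m<s,&F_s(t'')&=F_s(t)-\tau .
\end{align*}
If $t''=t'$ we are done. This is what happens if $t-t'$ has only one non--zero entry.

Otherwise the signs of $t''-t'$ arise from those of $t-t'$ by deleting at least one entry. So $t''-t'$ has $s''\le s$ sign changes. If $s''<s$, then the induction hypothesis, applied to $(t'',t')$ or to $(t',t'')$, gives $F_{s''}(t'')\ne F_{s''}(t')$, which is false. Hence $s''=s$. Then no run has been deleted completely, and the last sign is still positive. The induction hypothesis gives $F_s(t')<F_s(t'')<F_s(t)$.
\end{proof}

\begin{corollary}\label{C:signs}
If $t\ne t'$ in $\calM_T$ satisfy $F_m(t)=F_m(t')$ for all $m<N$, then $t-t'$ has at least $N$ sign changes.
\end{corollary}
\begin{proof}
If there were $s<N$ sign changes, Proposition~\ref{P:compare} would give $F_s(t)\ne F_s(t')$.
\end{proof}

\section{The Proof of Theorem~\ref{Th:lax}}\label{Se:proof1}

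\begin{lemma}\label{L:necessary}
Every local minimiser $u$ of order $N$ obeys $d(S(u))\le N$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:lax}~(ii) the set $S=S(u)$ is finite. Suppose $d(S)>N$. By Lemma~\ref{L:chain} there is an $S$--chain $\mathbf n=(n_0>\dots>n_N)$. Let $T=S\cup\{n_0,\dots,n_N\}$. The coordinates which decrease along $Y_{\mathbf n}$ are the $t_{n_j}$ with even $j$, and these are positive at $u$. So the integral curve from $t(u)$ stays in $\calM_T$ for small positive times. By Theorem~\ref{Th:quoted}~(a) it lifts to a continuous curve in $\calH^N$ starting at $u$: we keep the polar angle of each $(x_n,y_n)$ fixed. Along this curve $\phi_N$ is constant and $F_N$ strictly decreases. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:unique}
If $d(S(u))\le N$, $d(S(w))\le N$ and $\phi_N(u)=\phi_N(w)$, then $w\in\Iso(u)$.
\end{lemma}
\begin{proof}
Let $T=S(u)\cup S(w)$ and suppose $t(u)\ne t(w)$. After interchanging $u$ and $w$ if necessary, $t(u)-t(w)$ has positive last sign. By Corollary~\ref{C:signs} there are $n_0>\dots>n_N$ with $(-1)^j\big(t_{n_j}(u)-t_{n_j}(w)\big)>0$. For even $j$ this implies $t_{n_j}(u)>0$. So we have an $S(u)$--chain of length $N+1$, contrary to Lemma~\ref{L:chain}.
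\end{proof}

\noindent{\it Proof of Theorem~\ref{Th:lax}.}
(i) and (ii): Let $\alpha\in\calC_N$. By Lemma~\ref{L:lax}~(i) the fibre $\phi_N^{-1}(\alpha)$ contains a minimiser $u_\alpha$, and $d(S(u_\alpha))\le N$ by Lemma~\ref{L:necessary}. Every local minimiser in this fibre also obeys $d\le N$. Every element of the fibre with $d\le N$ belongs to $\Iso(u_\alpha)$ by Lemma~\ref{L:unique}. Conversely all $F_m$ are constant on $\Iso(u_\alpha)$ by \eqref{eq:p}, so this torus consists of minimisers in the fibre. This proves (i) and the first statement of (ii). Together with Theorem~\ref{Th:quoted}~(b) it shows that $\calG_N\to\calC_N$ is bijective.

The $\beta_n$ are pairwise distinct, so by \eqref{eq:vandermonde}
\begin{equation}\label{eq:rank}
\phi_N\text{ has rank }\min\{N,|T|\}\text{ at every point of }\calM_T .
\end{equation}
Since $|S|\le d(S)$, it is an immersion on each open orthant of $\calG_N$.

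(iii): Put $S=S(u_\alpha)$, and suppose first $d(S)\le N-1$. By (i) and (ii) for the order $N-1$, the torus $\Iso(u_\alpha)$ is the set where $F_{N-1}$ is minimal on a fibre of $\phi_{N-1}$. For $N=1$ this just says that $F_0$ is minimal at $u=0$ only. So $\phi_N^{-1}(\alpha)=\Iso(u_\alpha)$. Lowering the last component of $\alpha$ leads out of $\calC_N$, so $\alpha$ is not an interior point.

Now suppose $d(S)=N$, and let $\mu>F_N(u_\alpha)$. Choose an $S$--chain $n_0>\dots>n_{N-1}$ and a label $n_*>n_0$. Put $\mathbf n=(n_*,n_0,\dots,n_{N-1})$, and let $T$ be the union of $S$ and these labels. The field $-Y_{\mathbf n}$ preserves $\phi_N$. It decreases only coordinates with labels in $S$, and it increases all those with labels in $T\setminus S$. After a short time its flow therefore leads from $t(u_\alpha)$ to an interior point of $\calM_T$. This gives a smooth potential $u$ with $S(u)=T$, $\phi_N(u)=\alpha$ and $F_N(u)<\mu$. By \eqref{eq:rank} the map $\phi_N$ is a submersion at $u$. Hence $\alpha$ is interior to $\calC_N$.

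It remains to attain the value $\mu$. Choose smooth $e_0,\dots,e_{N-1}$ of mean zero with $dF_m(u)e_j=\delta_{mj}$ for $m,j<N$. Choose $\epsilon_0>0$ with $F_N(u)+\epsilon_0^2/2>\mu$. The functions $v_l=\sqrt2(2\pi l)^{-N}\cos(2\pi lx)$ tend to zero strongly in $\calH^{N-1}$ and weakly in $\calH^N$, and $\|v_l^{(N)}\|=1$. We apply the implicit function theorem in $\calH^{N-1}$. For large $l$ it gives continuous functions $\eta_j$ of $\epsilon\in[0,\epsilon_0]$ which vanish at $\epsilon=0$, tend to zero uniformly as $l\to\infty$, and satisfy
$$\phi_N(u_\epsilon)=\alpha\qquad\text{for}\qquad u_\epsilon=u+\epsilon v_l+\sum\nolimits_j\eta_j(\epsilon)e_j .$$
By Lemma~\ref{L:lax}~(i) we have $F_N(u_{\epsilon_0})\to F_N(u)+\epsilon_0^2/2$ as $l\to\infty$. For large $l$ the intermediate value theorem yields an $\epsilon$ with $F_N(u_\epsilon)=\mu$.\qed

\medskip
The orbital stability of finite gap tori is known by other methods \cite{McK,ND}. Part~(i) of the following corollary recovers it from the global variational principle.

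\begin{corollary}
Let $u$ be a potential with $g\ge1$ open gaps.
\begin{enumerate}[(i)]
\item Let $N\ge d(S(u))$. If $u_j\in\calH^N$ and $F_m(u_j)\to F_m(u)$ for $m=0,\dots,N$, then the distance in $\calH^N$ from $u_j$ to $\Iso(u)$ tends to zero.
\item For every integer $l\ge2$, regard $u$ as a function of period $l$. Then $u$ is a minimiser of order $N$ among functions of period $l$ if and only if $N\ge2g$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i): By Lemma~\ref{L:lax}~(i) every subsequence has a weak limit point $w$, with $\phi_N(w)=\phi_N(u)$ and $F_N(w)\le F_N(u)$. By Theorem~\ref{Th:lax} we have $w\in\Iso(u)$ and equality holds. So the norms $\|u_j^{(N)}\|$ converge to $\|w^{(N)}\|$ along this subsequence, and the convergence is strong.

(ii): The rescaling $w\mapsto l^2w(l\,\cdot)$ reduces the period to $1$ and multiplies each integral by a positive constant. It replaces $S(u)$ by $l\,S(u)$. This set consists of $g$ blocks of length one and does not contain $1$, so $d(l\,S(u))=2g$.
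\end{proof}

\section{The Hessian of $V$}\label{Se:hessian}
In this section we work in the interior of $\calM_T$, so all gaps with labels in $T$ are open. Hessians are taken with respect to the actions. Put $A_{mn}=X_nI_m$, and define numbers $\rho_n$ by expanding the Euler field:
\begin{equation}\label{eq:euler}
E=\sum_{m\in T}I_m\frac{\partial}{\partial I_m}=\sum_{n\in T}\rho_nX_n,\qquad\text{that is}\qquad I_m=\sum_{n\in T}A_{mn}\rho_n .
\end{equation}

\begin{lemma}\label{L:A}
For all $n\in T$ we have
\begin{align}\label{eq:A}
A_{mn}&=-\frac2\pi\int_{G_m}\frac{\gamma\,d\lambda}{(\lambda-\beta_n)^2}<0\quad\text{for }m\in T\setminus\{n\},&\sum_{m\in T}mA_{mn}&=\frac1\pi .
\end{align}
Moreover $A_{nn}>0$ and $\rho_n\ge I_n/A_{nn}$.
\end{lemma}
\begin{proof}
The first formula follows from \eqref{eq:p}, \eqref{eq:whitham} and an integration by parts along $C_m$. The function $p^2=\lambda-F_0/(2\lambda)+\dots$ is holomorphic outside the gaps, and across $G_m$ it jumps by $4m\pi i\gamma$. Cauchy's theorem gives the well known identity $F_0=2\pi\sum mI_m$. Since $X_nF_0=2$ by \eqref{eq:vandermonde}, the second formula follows, and with it $A_{nn}>0$.

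Suppose that $J=\{n\in T\mid\rho_n\le0\}$ is not empty. By \eqref{eq:A} the sum $\sum_{m\in J}mA_{mn}$ is positive for $n\in J$ and negative for $n\notin J$. Then \eqref{eq:euler} gives $\sum_{m\in J}mI_m\le0$, which is false. So all $\rho_n$ are positive, and \eqref{eq:euler} implies $I_n\le A_{nn}\rho_n$.
\end{proof}

The following residue formula is of the kind introduced by Krichever \cite{Kri}. Its qualitative consequence, the non--degeneracy on each $\calM_T$, is the result of \cite{BK} mentioned in the introduction.

\begin{proposition}\label{P:hessian}
For $j,n\in T$ we have $\Hess V(X_j,X_n)=48\,\delta_{jn}\,\rho_n\,\gamma''(\beta_n)^2$.
\end{proposition}
\begin{proof}
Let $q$ be the primitive, vanishing at $\lambda_0$, of
$$q'=\lambda p'+Ep=p'\Big(\lambda-\sum_{n\in T}\frac{\rho_n}{\lambda-\beta_n}\Big).$$
This is a polynomial divided by $\nu$. By \eqref{eq:p} the integrals of $\frac i\pi\lambda p'$ and $\frac i\pi Ep$ along $C_m$ are $-I_m$ and $I_m$. So $q$ is single valued on $\Omega$. It changes sign across $(-\infty,\lambda_0)$. There are constants $\varpi_m$ such that $q-\varpi_m$ changes sign across $G_m$ and vanishes at both end points. At infinity $q$ is odd in $k$ and $q=k^3/3+O(k^{-1})$. Values at points of a gap are taken from above. Then $p''(\beta_n)=i\gamma''(\beta_n)$ and $q'(\beta_n)=-\rho_np''(\beta_n)$.

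For a holomorphic function $f$ on $\Omega$ with an expansion $f=f_3k^{-3}+f_5k^{-5}+\dots$ at infinity, put
$$L(f)=-16f_5-24\sum_{m\in T}\varpi_m\,\frac i\pi\oint_{C_m}f\,d\lambda .$$
Suppose in addition that $\nu f$ is rational, with poles at most at the points $\beta_m$. Then $qf$ is holomorphic outside the gaps, and its $\lambda^{-1}$--coefficient at infinity is $f_5/3$. The function $(q-\varpi_m)f$ is meromorphic inside $C_m$, with a pole at most at $\beta_m$. So Cauchy's theorem gives
$$\frac{f_5}3=\sum_{m\in T}\frac{\varpi_m}{2\pi i}\oint_{C_m}f\,d\lambda+\sum_{m\in T}\Res_{\beta_m}\,(q-\varpi_m)f ,$$
which means
\begin{equation}\label{eq:bilinear}
L(f)=-48\sum_{m\in T}\Res_{\beta_m}\,(q-\varpi_m)f .
\end{equation}
By \eqref{eq:p} we have $L(X_np)=X_nF_1-24\sum_m\varpi_mX_nI_m$, and this vanishes by \eqref{eq:bilinear}. Hence $\partial F_1/\partial I_m=24\varpi_m$. In the same way \eqref{eq:p} now gives
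$$\Hess F_1(X_j,X_n)=X_jX_nF_1-\sum_{m\in T}\frac{\partial F_1}{\partial I_m}\,X_jX_nI_m=L(X_jX_np).$$
Put $\psi_j=p'/(\lambda-\beta_j)$. Applying $X_j$ to \eqref{eq:whitham} we obtain
$$X_jX_np=\Big(\frac{\psi_j}{\lambda-\beta_n}\Big)'+\chi\qquad\text{with}\qquad\chi=\frac{\psi_j-(X_j\beta_n)\,p'}{(\lambda-\beta_n)^2}.$$
The first summand is exact and $O(k^{-7})$, so $L$ annihilates it. Formula \eqref{eq:bilinear} applies to $\chi$, and the only possible pole of $\nu\chi$ is $\beta_n$. Since $p$ continues analytically through the interior of $G_n$, the function $X_jX_np$ is regular at $\beta_n$. So the principal part of $\chi$ there is $\psi_j(\beta_n)(\lambda-\beta_n)^{-2}$, where $\psi_j(\beta_n)=\delta_{jn}p''(\beta_n)$. Therefore
$$\Hess F_1(X_j,X_n)=-48\,\delta_{jn}\,p''(\beta_n)\,q'(\beta_n)=-48\,\delta_{jn}\,\rho_n\,\gamma''(\beta_n)^2 .$$
Finally $\Hess V=-\Hess F_1$.
\end{proof}

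\section{The Proof of Theorem~\ref{Th:convex}}\label{Se:proof2}
Fix $R>0$ and an interior point of $\calM_T$ with $I_n\le R$ for all $n$. We write $\lesssim$ and $\gtrsim$ for inequalities up to positive factors which depend only on $R$. In particular these factors do not depend on $T$.

\begin{lemma}\label{L:estimates}
For all $n\in T$ and all $m\in\bbN\setminus\{n\}$ we have $h_n\le2+R$ and
\begin{align*}
nh_n^2&\lesssim I_n\lesssim n,&|\gamma''(\beta_n)|&\gtrsim\frac1{n^2h_n},&|\lambda-\beta_n|&\gtrsim|m^2-n^2|\quad\text{for }\lambda\in G_m .
\end{align*}
\end{lemma}
\begin{proof}
We use the variable $z=\sqrt{\lambda-\lambda_0}$. Let $g_n=[z_n^-,z_n^+]$ and $z_n$ correspond to $G_n$ and $\beta_n$, so that $I_n=\frac4\pi\int_{g_n}z\gamma\,dz$. Put $K=\max_nh_n$ and $D(z)=\frac12\Delta(z^2+\lambda_0)$. The function $D$ is even and entire of exponential type one. All its roots are real, and $|D|\le\cosh K$ on $\bbR$. By Bernstein's inequality \cite{Boas} its first two derivatives obey the same bound on $\bbR$. In particular
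\begin{equation}\label{eq:taylor}
|D(z)|\ge\cosh h_n-\tfrac12(z-z_n)^2\cosh K\qquad\text{for }z\in\bbR .
\end{equation}

We first bound $K$. Suppose $K=h_n\ge2$. By \eqref{eq:taylor} we have $|D|\ge\frac12\cosh K\ge\cosh(K-1)$ on $[z_n-1,z_n+1]$. So this interval lies in $g_n$, whence $z_n\ge1$ and $R\ge I_n\ge\frac8\pi(K-1)$. In any case $K\le2+R$.

Next we recall two classical inequalities \cite{MO}. Extend $\IM p$ from the first quadrant to a function $\Gamma$ on the $z$--plane which is even in the real and the imaginary part of $z$. It is non--negative, harmonic outside the bands and their mirror images, and $\Gamma-|\IM z|$ is bounded. The maximum principle gives $\Gamma\ge|\IM z|$. So $dp/dz\ge1$ on the bands, and each band has length at most $\pi$. It also gives $\Gamma\ge\big|\IM\sqrt{(z-z_n^-)(z-z_n^+)}\big|$, by comparison on the complement of $\bbR\setminus(z_n^-,z_n^+)$. At the midpoint of $g_n$ this yields $z_n^+-z_n^-\le2h_n$.

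On the other hand $D$ varies by $2$ on each band, so each band has length at least $2/\cosh K$. Hence
$$m\lesssim z\lesssim m\qquad\text{and}\qquad|z-z_n|\gtrsim|m-n|\qquad\text{for }z\in g_m,\ m\ne n ,$$
where the first pair of bounds holds for every $m$. This proves the bound on $|\lambda-\beta_n|=|z^2-z_n^2|$, and also $I_n\lesssim n$. Since $\cosh h-\cosh\frac h2\ge\frac38h^2$, inequality \eqref{eq:taylor} shows that $\gamma\ge h_n/2$ on a subinterval of $g_n$ of length $\gtrsim h_n$. So $I_n\gtrsim nh_n^2$.

Finally, by Hadamard's product formula the derivative of $-D_z/D$ is $\sum_\zeta(z-\zeta)^{-2}$, summed over the roots $\zeta$ of $D$. The band next to $g_n$ contains a root, at a distance of at most $2K+\pi$ from $z_n$. As $D_z(z_n)=0$ and $|D(z_n)|\ge1$, we get $|D_{zz}(z_n)|\gtrsim1$. From $|\Delta|=2\cosh\gamma$ on $G_n$ we conclude
$$|\gamma''(\beta_n)|=\frac{|\Delta''(\beta_n)|}{2\sinh h_n}=\frac{|D_{zz}(z_n)|}{4z_n^2\sinh h_n}\gtrsim\frac1{n^2h_n}.\qedhere$$
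\end{proof}

\noindent{\it Proof of Theorem~\ref{Th:convex}.}
By \eqref{eq:A} and Lemma~\ref{L:estimates} we have $|A_{mn}|\lesssim m(m^2-n^2)^{-2}$ for $m\ne n$, and then
$$nA_{nn}=\frac1\pi+\sum_{m\ne n}m|A_{mn}|\lesssim1+\sum_{m\ne n}\frac1{(m-n)^2}\lesssim1 .$$
Since $4mn\le(m+n)^2$, these two bounds combine to
\begin{equation}\label{eq:schur}
n|A_{mn}|\lesssim\frac1{1+(m-n)^2}\qquad\text{for all }m,n\in T .
\end{equation}
Lemmata~\ref{L:A} and~\ref{L:estimates} give $\rho_n\ge I_n/A_{nn}\gtrsim n^2h_n^2$, and therefore $\rho_n\gamma''(\beta_n)^2\gtrsim n^{-2}$.

Write a tangent vector $\xi\in\bbR^T$ as $\sum_nnv_nX_n$, so that $\xi_m=\sum_nnA_{mn}v_n$. By \eqref{eq:schur} and Young's convolution inequality we have $\|\xi\|_{\ell^2}\lesssim\|v\|_{\ell^2}$. Now Proposition~\ref{P:hessian} yields
$$\Hess V(\xi,\xi)=48\sum_{n\in T}\rho_n\gamma''(\beta_n)^2n^2v_n^2\gtrsim\|v\|_{\ell^2}^2\gtrsim\|\xi\|_{\ell^2}^2 .$$
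This is the required inequality in the interior of $\calM_T$, with a constant $\varepsilon_R$ independent of $T$.

Now let $I\in\ell^2_+$ with $\sup_nI_n\le R$. Define $I^{(g)}$ by $I^{(g)}_n=\max\{I_n,R/g\}$ for $n\le g$ and $I_n^{(g)}=0$ for $n>g$. These are interior points of $\calM_{\{1,\dots,g\}}$ with entries at most $R$, and they converge to $I$ in $\ell^2$. By Theorem~\ref{Th:quoted}~(d) the Hessian is continuous on $\ell^2_+$. So the inequality holds at $I$ for all $\xi$ with finite support, and by density for all $\xi\in\ell^2$. In particular the derivative of $dV$ at $I$ is invertible.

For two points $I,\tilde I\in\ell^2_+$ with entries at most $R$, integration along the segment between them gives
$$\big\langle dV(I)-dV(\tilde I),\,I-\tilde I\big\rangle\ge\varepsilon_R\|I-\tilde I\|_{\ell^2}^2 .$$
Hence $dV$ is injective.\qed

\end{document}
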